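\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\hAut}{hAut}
\DeclareMathOperator{\val}{val}
\newcommand{\Top}{\mathrm{Top}}

\title{Exotic symplectomorphisms of the standard ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

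\begin{document}

\begin{abstract}
Using in one step an analogue of the immersed Hatcher handles of Goette and Igusa, we construct compactly supported symplectomorphisms of the standard $\RR^{2n}$ which are the gluing maps of exotic spheres. Hence the group of compactly supported symplectomorphisms of $\RR^{2n}$ is disconnected, for $2n=42$ and for infinitely many other dimensions. The examples are supported near an isotropic lens space and are detected by pushing forward a smooth structure class. As applications, some exotic tori are symplectic, and the identity component of the symplectomorphism group of a linear torus need not be $C^0$-closed.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction and outline}

Let $\Symp_c(\RR^{2n})$ be the group of compactly supported diffeomorphisms preserving the standard symplectic form, with the $C^\infty$ topology. It is contractible for $n=1$ by Smale's theorem and for $n=2$ by Gromov's \cite{Gr}. For $n\ge3$ it is a well known problem to decide whether this group is connected. A sharper form of the problem asks whether an exotic diffeomorphism of the ball can preserve the standard form. Both questions are discussed in \cite{DU}; see also \cite{CKS}.

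We answer both questions by a method with a parallel in the theory of smooth bundles. Goette and Igusa \cite{GI} produce exotic smooth structures in three steps. They take one exotic disk bundle, which Hatcher made from a vector bundle that is trivial only in a weak sense. They plant copies of it along a submanifold, allowing several copies in each fiber. They then compute the smooth structure class of the result as a push-forward from that submanifold. Our construction has similar steps, for a disk bundle with a cyclic group action, and we show that twice the resulting handle is symplectic.

\subsection{Statement of results}

Let $\Gamma_m$ be the group of oriented homotopy $m$-spheres. A compactly supported diffeomorphism $f$ of $\RR^{2n}$ extends to $S^{2n}$ and gives a twisted sphere $\Sigma_f\in\Gamma_{2n+1}$. This depends only on the class of $f$ in $\pi_0\Diff_c(\RR^{2n})$.

\begin{thm}[Theorem \ref{main}]\label{intro main}
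Let $p=7$ and $2n=42$, or let $p$ be any prime congruent to $7$ modulo $8$ and $2n=(p-1)(p+4)$. Then there is an $f\in\Symp_c(\RR^{2n})$ for which $\Sigma_f$ has order $p$. In particular
\[
\pi_0\Symp_c(\RR^{2n})\to\pi_0\Diff_c(\RR^{2n})
\]
is nonzero, and $\Symp_c(\RR^{2n})$ is not connected.
\end{thm}

By Dirichlet's theorem the list of dimensions $42,66,594,1050,\dots$ is infinite. We make no claim about other dimensions, and we do not determine the order of $f$ in $\pi_0\Symp_c(\RR^{2n})$.

After rescaling, $f$ fits in any Darboux ball. For a torus this has the following consequences. A \emph{symplectic homeomorphism} is a homeomorphism which is locally a uniform limit of symplectic embeddings.

\begin{thm}[Theorem \ref{tori}]\label{intro tori}
Let $2n$ be as above and give $T^{2n}$ any linear symplectic form.
\begin{enumerate}
\item There is a closed symplectic manifold which is symplectically homeomorphic to the linear torus $T^{2n}\times T^2$ but is not diffeomorphic to it.
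\item There is a symplectomorphism of $T^{2n}$ which is a $C^0$-limit of Hamiltonian diffeomorphisms but is not smoothly isotopic to the identity.
\end{enumerate}
\end{thm}

Part (1) shows that exotic tori can carry symplectic forms, a question studied by Hajduk and Tralle \cite{HT}. Part (2) shows that the identity component of the symplectomorphism group of a closed manifold need not be $C^0$-closed in that group. This question goes back to \cite{LMP}; for its history and for positive results in dimension four see \cite{AMW}.

\subsection{Outline of the proofs}

Let $C$ be the cyclic group of order $p$, let $V$ be a unitary representation of $C$ which is free on the unit sphere, and let $L=S(V)/C$.

\subsubsection{Smooth handles}
Ewing \cite{Ew} found that, when $2$ has odd order modulo $p$, there are nontrivial $C$-vector bundles over $S^2$ which contribute nothing to the equivariant signature formula. Such a bundle takes the place of Hatcher's fiber homotopically trivial bundle. In Section 1 we use it to make a loop of compactly supported equivariant diffeomorphisms of $V$, or equivalently an equivariant disk bundle over $S^2$ with trivialized boundary.

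In Section 2 we plant many copies of this loop in $V$, and so extend it to a family of loops parametrized by a second representation $P$. The family defines a diffeomorphism of a vector bundle over $L$, which we call a lens space handle. An equivariant $K$-theory calculation shows that, for suitable $V$ and $P$, every embedding of this handle in Euclidean space of the same dimension produces an exotic sphere (Theorem \ref{detection}).

\subsubsection{Symplectic handles}
The cotangent lift of a loop of diffeomorphisms of $V$ is a Hamiltonian loop on $T^*V$. If we cut off its Hamiltonian, the time one map has compact support in the complement $W$ of the zero section. Applied to our family, this gives a compactly supported symplectomorphism of the manifold $\cW=(W\times P)/C$. Smoothly it consists of two lens space handles of the same sign (Lemma \ref{doubling}).

The evident isotopy from this map to the identity lives in the orbifold $(T^*V\times P)/C$, and it does not have compact support in $\cW$. On the other hand $\cW$ contracts conformally onto an isotropic copy of $L$. We choose $V$ and $P$ so that $T\cW$ is a trivial complex bundle. Gromov's $h$-principle then lets us move the symplectomorphism from $\cW$ into $\RR^{2n}$.

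\subsection{Comparison to earlier work}

The closest result is that of Casals, Keating and Smith \cite{CKS}. They realize an exotic diffeomorphism of a ball as a symplectomorphism, for a nonstandard form which comes from an overtwisted contact structure. They also obtain their map by cutting off a loop of contactomorphisms. Cotangent lifts of exotic diffeomorphisms were used by Dimitroglou Rizell and Evans \cite{DRE} to find nontrivial families of symplectomorphisms of cotangent bundles. Parametrized $h$-cobordism theory has recently been used to disprove the nearby Lagrangian conjecture \cite{OA}; our argument is independent of that one.

Smooth actions on spheres which have Ewing's normal bundles along a fixed $2$-sphere are due to Schultz \cite{Sch}. Theorem \ref{ewing loop} is a fiberwise version of his construction with control of the power of $p$. The reflection argument in its proof is a simple case of the odd primary splitting of Burghelea and Lashof \cite{BL}. Inserting a diffeomorphism along a framed submanifold is the idea of the Milnor--Munkres--Novikov pairings. From \cite{GI} we take the idea of planting several copies in each fiber (Proposition \ref{family}). We cannot use the theorems of \cite{GI}, since they are rational and our classes have finite order.

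\section{Ewing's example}

Throughout, $p\equiv7\pmod 8$ is prime, $h=(p-1)/2$, $C$ is cyclic of order $p$, and $I=[0,1]$.

\subsection{Representations}

Let $Q$ be the group of nonzero squares modulo $p$. Our assumption on $p$ says that $2\in Q$ and $-1\notin Q$. Fix a faithful character $\chi$ of $C$ and put
\[
E=\bigoplus_{j\in Q}\chi^j .
\]
Let $\fa=(1-\chi)$ be the augmentation ideal of the representation ring $R(C)$. The substitution $\chi\mapsto\zeta=e^{2\pi i/p}$ maps $\fa$ isomorphically onto the ideal $(1-\zeta)$ of $\ZZ[\zeta]$. Write $\val(x)$ for the $(1-\zeta)$-adic valuation of the image of $x\in R(C)$. For $r\ge1$ we then have
\[
\fa^r=\{x\in\fa:\val(x)\ge r\}.
\]
We will use the values
\begin{equation}\label{valuations}
\val(p)=2h,\qquad \val(1-\chi^j)=1\ \ (p\nmid j),\qquad \val(E-\ov E)=h .
\end{equation}
The last one holds because $E-\ov E$ maps to a Gauss sum, whose square is $-p$.

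Let $V$ be a unitary representation of complex dimension $d$ without trivial summands. Taking associated bundles gives an isomorphism \cite[2.7.6]{At}
\begin{equation}\label{K of lens}
R(C)/\fa^d\cong K(S(V)/C).
\end{equation}

\begin{defn}\label{admissible}
Let $V,P$ be unitary representations of $C$ without trivial summands, of complex dimensions $d,e$, and let $n=2d+e$. The pair $(V,P)$ is {\bf admissible} if the following hold.
\begin{enumerate}
\item $E\subseteq V$, $5\le d\le p-1$, and the Kervaire--Milnor group $bP_{2d+2}$ has order prime to $p$.
\item $V+\ov V+P-n\in\fa^d$.
\item There is an integer $k$ with $1\le k<d$, $n=(2k+3)h$ and $e<k(p-1)$.
\end{enumerate}
\end{defn}

\begin{eg}\label{eg42}
Let $p=7$ and
\[
V=\chi+\chi^2+3\chi^4,\qquad P=\chi^2+\chi^4+4\chi^5+5\chi^6 .
\]
Then $d=5$, $e=11$, $n=21$, and (3) holds with $k=2$. The group $bP_{12}$ has order $992$ \cite{KM}, so (1) holds. The representation $V+\ov V+P=\sum_{j=1}^6j\chi^j$ maps to $7/(\zeta-1)$, which has valuation $5$. Since $\val(21)=6$, this gives (2).
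\end{eg}

\begin{eg}\label{eggeneral}
For any of our primes let $V=E\oplus\ov E$ and let $P$ be the sum of $p$ copies of $E$. Then $d=p-1$, $e=ph$ and $2n=(p-1)(p+4)$. Condition (1) holds because $bP_{2d+2}$ has order at most $2$ when $d$ is even. Condition (2) holds because $V-d=\ov V-d$ maps to $-p$ and $P-e=p(E-h)$. Condition (3) holds with $k=h+1$.
\end{eg}

From now on $(V,P)$ is admissible and $L=S(V)/C$. Thus $\dim L=2d-1\ge9$.

\subsection{Homotopy theory and surgery}

For real $t$ let $\nu_t$ act on $V$ by the scalar $e^{2\pi it}$ on $E$ and by the identity on $E^\perp$. An equivariant diffeomorphism of $V$ fixes the origin. We say that a loop $g_t$, $t\in I$, of such diffeomorphisms has {\bf degree} $N$ if $Dg_t(0)$ is homotopic to $\nu_{Nt}$ as a loop of equivariant real linear automorphisms. All loops of diffeomorphisms are based at the identity.

\begin{thm}\label{ewing loop}
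There is a loop of equivariant diffeomorphisms of $V$, supported in the open unit ball, whose degree is divisible by $p$ but not by $p^2$.
\end{thm}

\begin{proof}
Let $\tau(x,t)=(\nu_tx,t)$. This diffeomorphism of $L\times I$ is the identity on the boundary. We will show that $\tau^N$ is isotopic to the identity relative to the boundary, for some $N$ which contains $p$ exactly once.

This will prove the theorem. Indeed, rotate a small ball in $V$ by $\nu_{Nt}$, and damp the angle to zero across a spherical shell. This is a path of equivariant diffeomorphisms from the identity to a lift of $\tau^{\pm N}$ supported in the shell. The lifted isotopy closes it to a loop without moving the small ball.

Let $\cS$ be the group of smooth simple structures on $L\times D^2$ relative to the boundary. The pseudoisotopy classes of diffeomorphisms of $L\times I$ relative to the boundary form the group $\pi_1\wt\Diff(L)$. Surgery theory \cite{Wa} gives exact sequences of abelian groups
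\begin{gather*}
\cS\to\pi_1\wt\Diff(L)\to\pi_1\hAut(L),\\
\LL^s_{2d+2}(\ZZ C)\to\cS\to[\Sigma^2L_+,G/O].
\end{gather*}

\emph{Step 1: $\tau^2$ lifts to $\cS$.}
The loop $\nu$ lies in the space of equivariant self-maps of $S(V)$. This is the space of sections of an oriented $S^{2d-1}$-bundle over $L$. The primary obstruction maps its fundamental group to $H^{2d-2}(L;\ZZ)=\ZZ/p$, and the kernel is a quotient of $H^{2d-1}(L;\ZZ/2)$.

The primary obstruction of $\nu$ is, up to sign, the Euler class of the $V$-bundle over $S^2\times L$ clutched by $\nu$. Let $u=c_1(\chi)\in H^2(L)$ and let $s$ generate $H^2(S^2)$. The Chern roots of this bundle are $ju+s$ for $j\in Q$, together with multiples of $u$. So its Euler class is a multiple of
\[
\Big(\sum_{j\in Q}j^{-1}\Big)su^{d-1}.
\]
The sum in $\ZZ/p$ is unchanged by multiplication by $2\in Q$, so it is zero. Hence $\tau^2$ is trivial in $\pi_1\hAut(L)$ and lifts to some $y\in\cS$.

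\emph{Step 2: normal invariants.}
The group $[\Sigma^2L_+,G/O]$ is finite, since the rational cohomology of $\Sigma^2L_+$ lies in degrees $2$ and $2d+1$. At the prime $p$, the space $G/O$ is the product of $BSO$ and a $(2p(p-1)-3)$-connected space \cite[Ch.~5]{MM}. So the $p$-primary part of our group embeds, by complexification and Bott periodicity, in the torsion subgroup $\fa/\fa^d$ of $K(L)$. This is killed by $p$, because $p\fa=\fa^p$ and $d<p$.

It follows that for some $N_1$ prime to $p$ the element $pN_1y$ is the image of some $z\in\LL^s_{2d+2}(\ZZ C)$. Put $N_2=2pN_1$. Then $z$ maps to $\tau^{N_2}$.

\emph{Step 3: the multisignature.}
Glue two copies of $L\times D^2$ by $\tau^{N_2}$. The result is $S(\eta)/C$, where $\eta$ is the $C$-vector bundle over $S^2$ clutched by $\nu_{N_2t}$. By the definition of the action of the surgery group, there is a normal cobordism from $L\times S^2$ to $S(\eta)/C$ with obstruction $\pm z$. The multisignature of $z$ at an element $c\ne1$ of $C$ is therefore, up to sign, the difference of the $\rho$-invariants of these two manifolds at $c$ \cite[14B]{Wa}.

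We compute the $\rho$-invariant of $S(\eta)/C$ from the disk bundle $D(\eta)$, which has no middle dimensional homology. By the equivariant signature theorem \cite{AS} it is, up to sign,
\[
\Big\langle\prod_{r=1}^d\coth(x_r+i\theta_r/2),\,[S^2]\Big\rangle .
\]
Here the $x_r$ are the Chern roots of $\eta$ and the $\theta_r$ are the rotation angles of $c$. The roots are $\pm N_2s$ on $E$, all with the same sign, and zero on $E^\perp$. The logarithmic derivative of $\coth x$ is $-2/\sinh 2x$. So, if $\chi(c)=e^{i\theta}$, the invariant is a multiple of
\[
\sum_{j\in Q}\frac1{\sin j\theta}=\sum_{j\in Q}\frac1{\sin 2j\theta}
=\sum_{j\in Q}(\cot j\theta-\cot 2j\theta)=0 .
\]
The first and last equalities use $2Q=Q$. This is Ewing's relation. The same formula gives zero for $L\times S^2$.

Thus the multisignature of $z$ is a multiple of the regular representation. It agrees with the multisignature of the component of $z$ in the summand $\LL_{2d+2}(\ZZ)$. The kernel of the multisignature is a finite $2$-group \cite[13A]{Wa}. So $2^rz\in\LL_{2d+2}(\ZZ)$ for some $r$. This summand acts on $\cS$ through $bP_{2d+2}$, whose order is prime to $p$. We conclude that $\tau^{N_3}$ is pseudoisotopic to the identity, for some $N_3$ which contains $p$ exactly once.

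\emph{Step 4: from pseudoisotopy to isotopy.}
Since $\dim L\ge7$, every pseudoisotopy of $L\times I$ is isotopic to the suspension of a pseudoisotopy of $L$, by Igusa's stability theorem \cite{Ig}. The suspension applies the given pseudoisotopy along each ray of a half disk in $I\times I$, centered at the midpoint of the top edge. Its top end therefore commutes with the reflection $r(x,t)=(x,1-t)$ of $L\times I$. So $\tau^{N_3}$ is isotopic to
\[
r\tau^{N_3}r=\tau^{-N_3},
\]
and we can take $N=2N_3$.
\end{proof}

\subsection{The smooth structure class}\label{class}

We recall the integral form of the smooth structure class; see \cite[Essays IV, V]{KS}. Let $M$ be a smooth manifold without boundary, with one point compactification $M^+$. Let $f\in\Diff_c(M)$ be given together with a compactly supported topological isotopy from the identity to $f$, stationary near its ends.

The trace of the isotopy is a homeomorphism of $M\times I$. It gives a second vector bundle structure on the tangent microbundle, which agrees with the first outside a compact subset of the interior. The stable difference of the two structures is a class
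\[
\Theta(f)\in[\Sigma M^+,\Top/O].
\]
This set is an abelian group, since $\Top/O$ is an infinite loop space. The first three properties below follow directly from the definition.

\begin{enumerate}
\item[(S1)] $\Theta$ does not change when the isotopy is continued by a smooth isotopy. It is additive for maps and isotopies with disjoint supports.
\item[(S2)] Let $j:M\to M'$ be an open embedding, and let $j_*f$ be $jfj^{-1}$ extended by the identity. Then $\Theta(j_*f)$ is the composite of $\Theta(f)$ with the collapse map $\Sigma M'^+\to\Sigma M^+$.
\item[(S3)] The image of $\Theta(f)$ in $\wt{KO}(\Sigma M^+)$ is, up to sign, the class of the automorphism $Df:TM\to f^*TM\cong TM$. The last identification is given by the isotopy.
\item[(S4)] For $M=\RR^m$, $m\ge6$, the isotopy exists and is unique up to homotopy by the Alexander trick. The class $\Theta(f)$ corresponds to $\Sigma_f$ under $\pi_{m+1}(\Top/O)\cong\Gamma_{m+1}$.
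\end{enumerate}

The groups $\pi_i(\Top/O)$ are finite. They have no $p$-torsion when $i$ is even and $i<2p(p-1)-2$. This follows from \cite{KM}, since the first $p$-torsion in the cokernel of the $J$-homomorphism lies in degree $2p(p-1)-2$ \cite{To}.

\section{Variations of Ewing's example}

We extend the loop of Theorem \ref{ewing loop} to a family over $P$. The family gives a smooth handle and a symplectic handle, both with core $L$.

\subsection{Immersed handles}

In the immersed Hatcher construction several handles lie in one fiber, and each of them disappears where it becomes trivial. We describe such configurations by labelled little disks. This lets us work in a space whose homotopy groups are known, instead of in $\Diff_c(V)$.

\begin{prop}\label{family}
There is a smooth family of diffeomorphisms $g_{w,t}$ of $V$, for $(w,t)\in P\times I$, with the following properties.
\begin{enumerate}
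\item Each $g_{w,t}$ is supported in the unit ball. It is the identity when $t$ is near $0$ or $1$ and when $|w|$ is large.
\item $g_{cw,t}=c\,g_{w,t}\,c^{-1}$ for all $c\in C$.
\item The equivariant loop $g_{0,t}$ has degree $p^{k+1}m$, where $m$ is prime to $p$ and $k$ is as in Definition \ref{admissible}.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cD$ be the space of finite sets of round disks in the unit ball of $V$, with disjoint interiors and with labels in $S^1=\RR/\ZZ$. A disk is deleted when its label is $0$. The group $C$ acts on $\cD$ by moving the disks. This action extends to the connected group $U(V)$, so it is trivial on homotopy groups. By May's approximation theorem \cite{May} there is a weak equivalence
\[
\cD\simeq\Omega^{2d}S^{2d+1}.
\]
The class of a loop in $\pi_1\cD=\ZZ$ is the total winding number of its labels.

Let $g_t$ be the loop of Theorem \ref{ewing loop}, of degree $N$. Insert a translated and rescaled copy of $g_t$ in every disk with label $t$. This defines a continuous map
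\begin{equation}\label{insert}
\cD\to\Diff_c(V).
\end{equation}
Since each $g_t$ commutes with $C$, the map is equivariant for the conjugation action on $\Diff_c(V)$.

Let $\ell$ be the following loop of fixed points of $\cD$. At time $t$ it has one disk centered at the origin with label $pt$, and a free orbit of $p$ further disks, each with label $-t$. Its total winding number is zero. Its image under \eqref{insert} has degree $pN$.

Consider the group $A$ of equivariant homotopy classes of maps $S(P)\to\Omega\cD$. The action on $S(P)$ is free. Filtering by skeleta shows that $A$ is built from subquotients of the groups
\[
H^i\big(S(P)/C;\ \pi_{2d+1+i}(S^{2d+1})\big),\qquad 0\le i\le 2e-1 .
\]
The constant map with value $\ell$ lies in the subgroup $A_1$ of positive filtration, because $\ell$ is null homotopic in $\cD$.

For $i>0$ the coefficient groups are finite. For $0<i<2d(p-1)-2$ and $d\le p-1$, their $p$-primary part is $\ZZ/p$ if $2(p-1)$ divides $i+1$ and is zero otherwise \cite[Ch.~XIII]{To}. Since $e<k(p-1)$ and $k<d$, all our positive $i$ lie in this range, and at most $k-1$ of them contribute a factor $\ZZ/p$. So the order of $A_1$ divides $p^{k-1}m'$ for some $m'$ prime to $p$.

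The constant map with value $\ell^{p^{k-1}m'}$ is therefore equivariantly null homotopic. Use $|w|$ as the parameter of the null homotopy. We get an equivariant map $P\to\Omega\cD$ which has this value near $0$ and is trivial for large $|w|$. Its composite with \eqref{insert} is a continuous equivariant family whose loop at $w=0$ has degree $p^km'N$.

Finally, make the loops stationary near their ends, and convolve in $(w,t)$ with an invariant mollifier of small support. This makes the family smooth. It preserves equivariance, the support condition and the degree.
\end{proof}

\subsection{Lens space handles}

Fix a smooth function $\beta:\RR\to I$ which is $1$ on $(-\infty,2]$ and $0$ on $[3,\infty)$. Let $U=V\oplus P$. The formula
\[
\bar g(x,w,r)=(g_{w,\beta(r)}(x),w,r)
\]
defines a compactly supported equivariant diffeomorphism of $U\oplus\RR$. The Alexander isotopy of $\bar g$ is equivariant too.

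\begin{defn}
The {\bf lens space handle} is the $2n$-manifold
\[
\cT=S(V)\times_C(U\oplus\RR)
\]
together with the diffeomorphism $g_L\in\Diff_c(\cT)$ induced by $\mathrm{id}\times\bar g$.
\end{defn}

The space $X=\Sigma\cT^+$ is the Thom space of $U\oplus\RR^2$ over $L$. It has dimension $2n+1$, and $H_{2n+1}(X)=\ZZ$. The fiberwise Alexander isotopy defines a class
\[
\theta=\Theta(g_L):X\to\Top/O .
\]

\begin{thm}[class of a lens space handle]\label{detection}
If $c:S^{2n+1}\to X$ has degree prime to $p$, then the $p$-primary component of $\theta\circ c\in\pi_{2n+1}(\Top/O)$ has order $p$.
\end{thm}

The proof uses the next cell of $BC$. Only vertical tangent microbundles enter the definition of $\theta$, and these are obtained from equivariant data on $U\oplus\RR^2$. So the same definition applies when $S(V)$ is replaced by any finite free $C$-complex, and it is natural in that complex. Let $L\cup e^{2d}$ be the $2d$-skeleton of $L'=S(V\oplus\chi)/C$, and let
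\[
Y=X\cup e^{2n+2}
\]
be the Thom space of $U\oplus\RR^2$ over it. Then $\theta$ extends to $\theta_Y:Y\to\Top/O$.

\begin{lem}\label{K class}
Let $\xi\in\wt K(Y)$ be the complexification of the stable vector bundle underlying $\theta_Y$. Then $\xi\ne0$, and $\xi$ restricts to zero on $X$.
\end{lem}

\begin{proof}
By (S3), $\pm\xi$ is associated to the equivariant class
\[
[D\bar g\otimes\CC]\in K_C^{-1}(U\oplus\RR).
\]
By the equivariant Thom isomorphism this class is $x$ times a generator, for a unique $x\in R(C)$. If we forget the action, the class comes from the finite group $\pi_{2d+2e+2}(\Top/O)$. So $x\in\fa$.

Now restrict to the fixed line $0\oplus\RR$. The generator restricts to the Euler class $\lambda_{-1}(U)$, which has valuation $d+e$. Along this line $D\bar g$ is triangular, with diagonal blocks $Dg_{0,\beta(r)}(0)$, $1$ and $1$. The complexification of $\nu_t$ acts by $e^{2\pi it}$ on a copy of $E$, by $e^{-2\pi it}$ on a copy of $\ov E$, and trivially on the rest. Hence
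\[
x\,\lambda_{-1}(U)=\pm p^{k+1}m\,(E-\ov E).
\]
From \eqref{valuations} and Definition \ref{admissible}(3) we get
\[
\val(x)=2h(k+1)+h-(d+e)=n-d-e=d .
\]
So $x$ lies in $\fa^d$ but not in $\fa^{d+1}$. By \eqref{K of lens} it is zero in $K(L)$ and nonzero in $K(L')$. It is still nonzero on $L\cup e^{2d}$, since the remaining cell of $L'$ has odd dimension. The Thom isomorphism now gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{detection}]
Localize all spaces and groups at $p$. The bottom cell of $Y$ is a sphere of even dimension $b=2d+2e+2$. By Definition \ref{admissible},
\[
b\le 2(p-1)^2<2p(p-1)-2 .
\]
So $\pi_b(\Top/O)=0$, and $\theta_Y$ factors through a map $\bar\theta$ on $\bar Y=Y/S^b$. Let $\bar\xi\in\wt K(\bar Y)$ be the complexified bundle of $\bar\theta$.

By Lemma \ref{K class}, $\xi$ is pulled back from $Y/X=S^{2n+2}$, say from $a$ times a generator. Since $H^{2n+2}(Y)=\ZZ/p$ and $\xi\ne0$, the coefficient $a$ is a unit. The map $\wt K(\bar Y)\to\wt K(Y)$ is injective because $b$ is even. So $\bar\xi$ is pulled back from the same class on $S^{2n+2}$.

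The space $\bar Y$ is $b$-connected, and $2n+1=(b+1)+(2d-2)$. This degree is in the stable range, and $2d-2<2p-3$. The positive stable stems below $2p-3$ have no $p$-torsion. Therefore the Hurewicz map
\[
\pi_{2n+1}(\bar Y)\to H_{2n+1}(\bar Y)=\ZZ/p
\]
is an isomorphism. It follows that $c$ extends to a map
\[
\bar c:Z=S^{2n+1}\cup_pe^{2n+2}\to\bar Y .
\]
In particular $\theta\circ c$ is killed by $p$.

The map $\bar c$ is an isomorphism on $H_{2n+1}$, and hence on $H^{2n+2}$. So $\bar c^*\bar\xi$ generates $\wt K(Z)=\ZZ/p$. Suppose that $\theta\circ c=0$. Then $\bar\theta\circ\bar c$ factors through the top cell of $Z$. But $\pi_{2n+2}(\Top/O)$ is finite and $\pi_{2n+2}(BU)$ is torsion free, so this forces $\bar c^*\bar\xi=0$. This is a contradiction.
\end{proof}

\subsection{Symplectic handles}

Using the real inner product, write $T^*V=V\times V$, with position $x$ and momentum $v$. Let $\omega=d\lambda$ be the canonical form, and let
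\[
W=\{(x,v):v\ne0\}.
\]
The group $C$ acts freely on $W$ and preserves $\lambda$. Let $\sigma$ be the standard symplectic form on $P$. For each $\kappa>0$ the form $\omega+\kappa\sigma$ descends to a symplectic form $\Omega_\kappa$ on the $2n$-manifold
\[
\cW=(W\times P)/C .
\]

Let $Z_{w,t}$ be the vector field on $V$ which generates the loop $t\mapsto g_{w,t}$. The cotangent lift of this loop is generated by the Hamiltonian $\langle v,Z_{w,t}(x)\rangle$. Let $\Phi_{w,t}$ be the flow of the compactly supported Hamiltonian
\[
\beta(|v|)\,\langle v,Z_{w,t}(x)\rangle .
\]
This flow agrees with the cotangent lift on a neighborhood of the zero section, which can be chosen independently of $(w,t)$. So $\Phi_{w,1}$ is the identity there, and it is a compactly supported symplectomorphism of $W$. The diffeomorphism
\[
(z,w)\mapsto(\Phi_{w,1}(z),w)
\]
of $W\times P$ is equivariant and compactly supported. Let $\Phi\in\Diff_c(\cW)$ be the induced map.

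The next lemma is the usual combination of the arguments of Thurston \cite{Th} and Moser.

\begin{lem}\label{moser}
For large $\kappa$, the map $\Phi$ is isotopic in $\Diff_c(\cW)$ to a symplectomorphism $F$ of $\Omega_\kappa$.
\end{lem}

\begin{proof}
We work equivariantly on $W\times P$. The form $\alpha=\Phi^*\lambda-\lambda$ is invariant and compactly supported. Since $\Phi$ preserves the coordinate $w$,
\[
\Phi^*\Omega_\kappa=\Omega_\kappa+d\alpha .
\]
Each $\Phi_{w,1}$ is symplectic, so $d\alpha$ vanishes on the fibers $W\times\{w\}$. Thus $\omega+s\,d\alpha$ is nondegenerate on the fibers for all $s\in I$. By compactness, $\Omega_\kappa+s\,d\alpha$ is nondegenerate for all $s\in I$ when $\kappa$ is large.

The Moser vector field of this path, with primitive $\alpha$, is invariant and vanishes where $\alpha$ does. Its flow $\psi_s$ satisfies $\psi_s^*(\Omega_\kappa+s\,d\alpha)=\Omega_\kappa$. Take $F=\Phi\circ\psi_1$.
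\end{proof}

We fix such a $\kappa$ and call $(\cW,F)$ the {\bf symplectic handle}. Its smooth isotopy class is given by the following lemma, whose proof is postponed to subsection \ref{doubling section}.

\begin{lem}[Doubling Lemma]\label{doubling}
There are open embeddings $j',j'':\cT\to\cW$, with disjoint relatively compact images and inducing the same orientation on $\cT$, such that $\Phi$ is isotopic in $\Diff_c(\cW)$ to $j'_*g_L\circ j''_*g_L$.
\end{lem}

Condition (2) of Definition \ref{admissible} is what allows us to plant the handle in Euclidean space. Let $\omega_0$ be the standard form on $\RR^{2n}$.

\begin{lem}[Embedding Lemma]\label{embedding}
Every compact subset of $\cW$ has a neighborhood with an open embedding $j$ into $\RR^{2n}$ such that $j^*\omega_0$ is a positive constant multiple of $\Omega_\kappa$.
\end{lem}

\begin{proof}
Identify $L$ with the isotropic submanifold $\{x=0,\ |v|=1,\ w=0\}/C$ of $\cW$. As a complex bundle, $T\cW|_L$ is associated to the representation
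\[
(V\otimes_\RR\CC)\oplus P=V\oplus\ov V\oplus P .
\]
It is stably trivial by Definition \ref{admissible}(2) and \eqref{K of lens}. Since $n>\dim L$, it is trivial. A trivialization restricts to an isotropic monomorphism $TL\to\CC^n$.

The inequality $n>\dim L$ also implies that $L$ embeds in $\RR^{2n}$, and that any two monomorphisms $TL\to\RR^{2n}$ are homotopic. Gromov's $h$-principle for subcritical isotropic embeddings \cite[12.4.1]{EM} therefore applies. It gives an isotropic embedding $L\to\RR^{2n}$ whose derivative is homotopic to our monomorphism through isotropic monomorphisms. The homotopy identifies the symplectic normal bundle of this embedding with that of $L$ in $\cW$. By the isotropic neighborhood theorem \cite{We}, a neighborhood of $L$ in $\cW$ embeds symplectically in $\RR^{2n}$.

Exchanging position and momentum identifies $W$ with $T^*(V\smallsetminus0)$. Logarithmic polar coordinates on $V\smallsetminus0$ then give an equivariant symplectomorphism
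\[
W\times P\cong T^*S(V)\times\RR^2\times P .
\]
Let $\mu_\epsilon$ multiply the covectors in $T^*S(V)$ by $\epsilon^2$ and the factor $\RR^2\times P$ by $\epsilon$. It descends to $\cW$ and satisfies $\mu_\epsilon^*\Omega_\kappa=\epsilon^2\Omega_\kappa$. For small $\epsilon$ it carries the given compact set into our neighborhood of $L$. Let $j$ be $\mu_\epsilon$ followed by the symplectic embedding.
\end{proof}

\section{Main Theorems}

We now assemble the results of Section 2, deduce the statements about tori, and supply the proof of the Doubling Lemma.

\subsection{The standard ball}

Theorem \ref{intro main} is the following theorem applied to Examples \ref{eg42} and \ref{eggeneral}.

\begin{thm}\label{main}
If $(V,P)$ is admissible, then there is an $f\in\Symp_c(\RR^{2n})$ for which $\Sigma_f\in\Gamma_{2n+1}$ has order $p$.
\end{thm}

\begin{proof}
Choose a compact subset of $\cW$ which contains the images of $j'$ and $j''$ and the supports of the isotopies in Lemmas \ref{moser} and \ref{doubling}. Let $j$ be given by Lemma \ref{embedding}. Conjugation by a conformally symplectic map preserves symplectomorphisms. So
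\[
f_0=j_*F\in\Symp_c(\RR^{2n}).
\]
This map is isotopic in $\Diff_c(\RR^{2n})$ to $(jj')_*g_L\circ(jj'')_*g_L$.

Let $c',c'':S^{2n+1}\to X$ be the suspended collapse maps of $jj'$ and $jj''$. By (S1) and (S2),
\[
\Theta(f_0)=\theta\circ(c'+c'')\in\pi_{2n+1}(\Top/O).
\]
The embedding $j$ preserves orientation, and $j',j''$ induce the same orientation on $\cT$. So $c'+c''$ has degree $\pm2$. By Theorem \ref{detection} and (S4), the $p$-primary component of $\Sigma_{f_0}$ has order $p$. Since $f\mapsto\Sigma_f$ is a homomorphism to a finite group, a suitable power of $f_0$ has the required property.
\end{proof}

\subsection{Tori}

Let $f$ be as in Theorem \ref{main}. For $0<r\le1$ put $f_r(z)=rf(z/r)$, and let $f_0$ now denote the identity. After rescaling we may assume that $f$ is supported in a small round ball about the origin, which we identify with a Darboux ball in a linear torus $(T^{2n},\omega)$. All the $f_r$ then act on $T^{2n}$.

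Let $M_f$ be the mapping torus of $f$, with circle coordinate $t$. The form $\omega+dt\wedge ds$ makes $M_f\times S^1$ a closed symplectic manifold.

\begin{thm}\label{tori}
\mbox{}
\begin{enumerate}
\item $M_f\times S^1$ is symplectically homeomorphic to $T^{2n}\times T^2$ but not diffeomorphic to it.
\item $f$ is a $C^0$-limit of Hamiltonian diffeomorphisms of $T^{2n}$, and it is not smoothly isotopic to the identity of $T^{2n}$.
\end{enumerate}
\end{thm}

\begin{proof}
Since $H^1_c(\RR^{2n})=0$, the symplectic isotopy $f_r$, $r>0$, is generated by compactly supported Hamiltonians $H_r$. Scaling shows that $H_r(z)=rH_1(z/r)$. Put $H_0=0$. Then $f_r$, $f_r^{-1}$ and $H_r$ depend continuously on $r\in I$ in the uniform topology.

For a smooth function $\gamma:I\to I$ define a homeomorphism of $T^{2n}\times I\times S^1$ by
\[
\Psi_\gamma(z,t,s)=\big(f_{\gamma(t)}z,\ t,\ s\pm\gamma'(t)H_{\gamma(t)}(f_{\gamma(t)}z)\big).
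\]
With the sign dictated by the convention for Hamiltonian vector fields, this is the usual suspension of a Hamiltonian isotopy. So it is a symplectomorphism when $\gamma>0$.

Now let $\gamma$ be $0$ near $t=0$ and $1$ near $t=1$. Then $\Psi_\gamma$ is the uniform limit, as $\delta\to0$, of the symplectomorphisms $\Psi_{\delta+(1-\delta)\gamma}$. It is the identity near $t=0$ and $f\times\mathrm{id}$ near $t=1$. Hence it descends to a symplectic homeomorphism
\[
T^{2n+2}\to M_f\times S^1 .
\]

The manifold $M_f$ is the connected sum of $T^{2n+1}$ with $\pm\Sigma_f$. So $M_f\times S^1$ is a smoothing of $T^{2n+2}$ which is classified by
\[
T^{2n+2}\to T^{2n+1}\to S^{2n+1}\xrightarrow{\ \pm\Sigma_f\ }\Top/O .
\]
The map $T^{2n+2}\to S^{2n+1}$ has a stable right inverse, and $\Top/O$ is an infinite loop space. So this class is nonzero. Every homeomorphism of a torus of dimension at least $5$ is pseudoisotopic to a linear map, by the topological rigidity of the product of a torus and an interval (\cite[15A]{Wa}, \cite[Essay V]{KS}). Consequently a smoothing which is diffeomorphic to the standard torus is concordant to it and has class zero. This proves (1).

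If $f$ were smoothly isotopic to the identity, $M_f$ would be a standard torus, contrary to (1). Finally, the maps $ff_r^{-1}$ are Hamiltonian for $r>0$, and they converge uniformly to $f$ as $r\to0$. This proves (2).
\end{proof}

\subsection{Doubling lemma}\label{doubling section}

We show first that the isotopy class of $\Phi$ depends only on the behavior of the cotangent lifts near the zero section. We then deform these lifts to $g\times g$ near the diagonal, where the two factors can be cut off separately.

\begin{proof}[Proof of Lemma \ref{doubling}]
We omit $w$ from the notation and write $g_t=g_{w,t}$. All the formulas below depend smoothly on $w$, give the identity for large $|w|$, and use only the linear structure and the inner product of $V$. So they are equivariant on $T^*V\times P$ and descend to $\cW$.

\emph{Step 1: cutting off a loop.}
Let $A_t$ be a loop of diffeomorphisms of $V\times V$ which preserves the zero section $\{v=0\}$ and is the identity on $\{|x|\ge2,\ |v|\le1\}$. By a \emph{cutoff} of $A$ we mean a compactly supported time dependent vector field which agrees near the zero section with the generator of $A$. One cutoff is the generator multiplied by $\beta(3|v|)$.

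The flow of a cutoff agrees with $A_t$ on a smaller neighborhood of the zero section. So its time one map lies in $\Diff_c(W)$. The cutoffs of $A$ form a convex set, and the displayed choice depends smoothly on $A$. Hence the isotopy class of the time one map is independent of the cutoff, and it does not change when $A$ is deformed through loops of this kind. By compactness, the neighborhoods can be chosen uniformly in all the parameters.

By definition, $\Phi$ is obtained in this way from the loop
\[
(x,v)\mapsto\big(g_t(x),\,(Dg_t(x)^{-1})^{\mathsf T}v\big).
\]

\emph{Step 2: deforming the loop.}
Write $Dg_t(x)=OS$ with $O$ orthogonal and $S$ positive definite. The loops
\[
(x,v)\mapsto(g_t(x),\,OS^sv),\qquad -1\le s\le1,
\]
join the cotangent lift to the tangent lift. The loops
\[
(x,v)\mapsto\Big(g_t(x),\ \frac{g_t(x+sv)-g_t(x)}s\Big),\qquad 0<s\le1,
\]
extend smoothly to the tangent lift at $s=0$. All these loops satisfy the conditions of Step 1, since $g_t$ is supported in the unit ball.

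Introduce the coordinates $x$ and $y=x+v$. The zero section becomes the diagonal, and the loop at $s=1$ becomes $g_t\times g_t$.

\emph{Step 3: two handles.}
Define compactly supported isotopies of $V\times V$ by
\[
K'_t(x,y)=(g_{t\beta(|y|)}(x),\,y),\qquad
K''_t(x,y)=(x,\,g_{t\beta(|x|)}(y)).
\]
We claim that $K'_tK''_t=g_t\times g_t$ on $\{|x-y|\le1\}$. If $|x|,|y|\le2$, this holds because $\beta=1$ on $[0,2]$ and $g_t$ preserves the ball of radius $2$. Otherwise $|x|$ and $|y|$ both exceed $1$, and both sides fix $(x,y)$.

So the generator of $K'_tK''_t$ is a cutoff of $g_t\times g_t$. By Steps 1 and 2, $\Phi$ is isotopic in $\Diff_c(\cW)$ to the map induced by $K'_1K''_1$.

Since $g_0=g_1=\mathrm{id}$, the family $K'_1$ has compact support in
\[
T'=\{|x|<\tfrac54,\ \ \tfrac74<|y|<4,\ \ |w|<R\}\subset W\times P
\]
for a large $R$. Write $y=ru$ with $u\in S(V)$. In these coordinates $K'_1$ is
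\[
(u,x,w,r)\mapsto(u,\,g_{w,\beta(r)}(x),\,w,\,r),
\]
which is $\mathrm{id}\times\bar g$. Stretch the coordinates $|x|$, $|w|$ and $r$ away from the support. This identifies $T'/C$ with $\cT$ and $K'_1$ with $g_L$, and it defines the embedding $j'$.

The involution $(x,y,w)\mapsto(y,x,w)$ of $W\times P$ commutes with $C$ and conjugates $K'_1$ to $K''_1$. It moves $T'$ off itself. It preserves orientation because the real dimension of $V$ is even. Let $j''$ be $j'$ followed by the induced involution of $\cW$. Then $K'_1K''_1$ induces $j'_*g_L\circ j''_*g_L$, as required.
\end{proof}

\end{document}
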